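# Invariant hypersurfaces of convex billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimension three and higher, ellipsoids are the only convex billiard tables with caustics. M. Bialy asked whether other tables can still have non-trivial invariant hypersurfaces in phase space. We show that they can, in every dimension $d\ge3$. Our hypersurfaces separate the glancing trajectories from the steep ones, as a convex caustic would. In $\mathbb R^3$, every odd deformation of the ball can be corrected at second order so as to carry one, which gives examples without any symmetry. The proof writes the reflection law as a midpoint rule on the cone over the contact manifold $\mathbb{RP}^3$.

## 1 Introduction

In 1973, V. Lazutkin [La] proved that a sufficiently smooth planar billiard table of positive curvature has caustics near its boundary. The lines tangent to a caustic form invariant curves in the phase cylinder, and no trajectory can cross them.

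In the 1990s, M. Berger [Be] and P. Gruber [Gr] showed that in $\mathbb R^d$, $d\geq3$, only ellipsoids have caustics. Invariant tori may still exist [KP], but they are too thin to separate the phase space. Indeed, A. Clarke and D. Turaev [CT] found generic classes of tables with trajectories that drift to the boundary.

An invariant hypersurface, however, need not consist of the tangent lines of a caustic. Bialy asked for a table other than an ellipsoid having one, and for a description of its geometry and dynamics [BFG, Bialy's Problem 4]. M. Berezovik and Bialy [BB] constructed such hypersurfaces for outer billiards, and recorded in 2025 that for ordinary billiards the existence of non-trivial examples was open. The natural candidates, hypersurfaces of constant reflection angle, occur only for balls [Bi1, Bi2]. The integrable cones of A. Mironov and S. Yin [MY] are unbounded and singular.

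A table of revolution has the level sets of angular momentum as trivial examples, but these do not confine the reflection angle. We therefore take the problem in a strong form: *can a table other than an ellipsoid have an invariant hypersurface that separates glancing trajectories from steep ones?* We call such a hypersurface a *barrier* (Definition 2.1).

**Theorem.** *For every $d\geq3$ there are $C^\infty$ convex tables in $\mathbb R^d$, arbitrarily $C^\infty$-close to the ball, that are not ellipsoids and have a barrier.*

*For $d=3$, let $f$ be any smooth odd function on $S^2$ and let $\delta\in(0,\pi/2)$ be Diophantine. Then there is a smooth family of tables with support functions $1+\varepsilon f+O(\varepsilon^2)$, each with a barrier on which the billiard map is smoothly conjugate to the Hopf rotation $x\mapsto xe^{i\delta}$ of $\mathbb{RP}^3$. For suitable $f$ and small $\varepsilon\neq0$, these tables have trivial isometry group.*

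For $d\ge4$ our tables are bodies of revolution, although their barriers are not level sets of angular momentum.

Our way of writing the reflection law is suggested by the outer contact billiard of A. Chavez-Caliz and C. Jackman [CJ]. They study a reflection on $\mathbb{RP}^3$ by lifting it to the symplectic cone $\mathbb R^4\setminus0$. There it becomes $q-q'\mapsto q+q'$, with $q'$ along the symplectic gradient of a function at $q$. We apply this to the ordinary billiard in $\mathbb R^3$. The lines missing the origin form a cone over $\mathbb{RP}^3$, and the reflection law takes the same form on it. The equation for a barrier then lives in a vector space and has a variational structure. Its only obstruction is a function on the set of Hopf circles, which we remove by changing the table.

The remaining tools also have a history.

- Removing an obstruction with the Funk transform and the Nash–Moser theorem is V. Guillemin's method for Zoll metrics [Gu]. We follow the version of Ambrozio, Marques and Neves [AMN]; see also [ABB, AG]. The new difficulty here is the presence of small divisors.
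- We treat the small divisors by differentiating the approximate solution, as in [LM, LGJV].
- The action is of Percival's type [Pe], and midpoint generating functions go back to Poincaré.
- The generating function $h(u-u')$ is taken from [Bi1].

Section 2 sets up the notation and Section 3 contains examples. Section 4 derives the midpoint rule and the action. Section 5 proves the theorem (see Theorems 5.1 and 5.2 and Corollary 5.1). Section 6 lists some questions. Appendix A inverts the perturbed Funk transform.

## 2 Barriers and the cone over $\mathbb{RP}^3$

A *table* is a convex body $\Omega\subset\mathbb R^d$ with smooth boundary of positive curvature. Its support function is denoted by $h$. Functions on the unit sphere, such as $h$ and its variations, are extended to be homogeneous of degree one. Thus $\nabla h(n)$ is the boundary point with outer normal $n$.

The billiard map $T$ acts on the space $\mathbb A$ of oriented lines meeting the interior of $\Omega$. Recording the exit point of a line and the tangential component of its direction identifies $\mathbb A$ with the open unit ball bundle of $\partial\Omega$.

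**Definition 2.1.** A *barrier* is a compact smooth $T$-invariant hypersurface $\Sigma\subset\mathbb A$ that meets each fiber transversally, in a closed positively curved hypersurface surrounding the origin.

The complement of a barrier has two components. Exactly one of them is relatively compact, so $T$ preserves each. Apart from invariance, the conditions of the definition persist under $C^\infty$-small changes of $\Omega$ and $\Sigma$.

Until §5.4 we take $d=3$ and identify $\mathbb R^3$ with the imaginary quaternions. On $\mathbb H=\mathbb R^4$ put
$$\omega(z,w)=\langle zi,w\rangle,\qquad \lambda=\omega(z,dz),\qquad \omega(\,\cdot\,,X_F)=dF .$$
The kernel of $\lambda$ defines the standard contact structure of $\mathbb{RP}^3$.

**Definition 2.2.** The *line of* $z\in\mathbb H\setminus0$ is the oriented line with direction $u$ whose point closest to the origin is $m$, where
$$u(z)=zjz^{-1},\qquad m(z)=-zk\bar z .$$

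This identifies $(\mathbb H\setminus0)/\pm1$ with the space of oriented lines missing the origin.

**Proposition 2.1.** $\langle m,du\rangle=-2\lambda$.

*Proof.* Let $\eta$ be the imaginary part of $z^{-1}dz$. Then $du=2z(\eta\times j)z^{-1}$, so $\langle m,du\rangle=-2|z|^2\langle\eta,i\rangle$. On the other hand, $\lambda=|z|^2\langle\eta,i\rangle$. ∎

**Remark 1.** The antisymplectic map $z\mapsto zk$ reverses the orientation of lines. Rotations of $\mathbb R^3$ act by left multiplication by unit quaternions, and $-\mathrm{id}$ acts by $z\mapsto zi$. So $O(3)$ acts, up to sign, by linear symplectic maps that commute with the Hopf flow $z\mapsto ze^{i\theta}$.

**Definition 2.3.** The *center* and *half-chord* of a pair $Z,Z'\in\mathbb H$ are the vectors $q,q'$ such that
$$Z=q-q',\qquad Z'=q+q'.$$

When $q,q'$ are independent, the points $Z,Z'$ are harmonic conjugates with respect to $q,q'$ in $\mathbb{RP}^3$, as in [CJ, Definition 2.3]. Unlike there, we will have $\omega(q,q')\ne0$, and the reflection will not commute with scaling.

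## 3 Examples

### 3.1 The ball

Let $\Omega$ be the unit ball and let $|Z|^2=\cos\alpha$, with $0<\alpha<\pi/2$. The line of $Z$ meets the sphere at angle $\alpha$, and it is reflected to the line of $Z'=Ze^{i\alpha}$. To check this, rotate so that $Z$ is real and positive. The exit point is then $\sin\alpha\,j-\cos\alpha\,k$, and the new direction is $e^{2i\alpha}j$.

The center and half-chord satisfy
$$|q|^2=\cos\alpha\,\cos^2\tfrac\alpha2,\qquad q'=\tan\tfrac\alpha2\;qi .$$
Both $|Z|^2$ and $|q|^2$ have negative derivative in $\alpha$. Hence $Z\mapsto q$ is a diffeomorphism onto a spherical shell, and
$$q'=\kappa(|q|^2)\,qi\qquad\text{with }\kappa'\neq0. \tag{1}$$
For each $\alpha$, the lines with $|Z|^2=\cos\alpha$ form a barrier.

### 3.2 Ellipsoids and tables of revolution

In an ellipsoid, the lines tangent to a smaller confocal ellipsoid form a barrier.

In a table of revolution, a conserved component of the angular momentum is linear on each fiber of $\mathbb A$. Its level sets are therefore never barriers.

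**Remark 2.** An invariant hypersurface whose trajectories avoid part of the boundary survives small changes of that part. Barriers cannot be produced in this way, since they involve every boundary point.

## 4 The midpoint rule

From now on we fix a *Diophantine* angle $\delta\in(0,\pi/2)$. This means that $|\sin l\delta|\ge c\,l^{-\tau}$ for some $c,\tau>0$ and all integers $l\ge1$. Almost every angle is Diophantine.

We use the tame Fréchet spaces and smooth tame maps of Hamilton [Ha, Part II], with the following standard facts.

- The image of a tame linear projection in a space of smooth functions on a compact manifold is a tame space.
- Nonlinear differential operators, composition of maps, and inversion of diffeomorphisms are smooth tame.
- Compositions of smooth tame maps are smooth tame.

Let $U\subset\mathbb H$ be a thin closed shell around the sphere $|q|^2=\cos\delta\cos^2(\delta/2)$.

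**Proposition 4.1.** *For $h$ near $1$ there is a function $F_h\in C^\infty(U)$, smooth tame in $h$, with the following properties.*

1. *For $q\in U$, the line of $Z=q-X_{F_h}(q)$ is reflected to the line of $Z'=q+X_{F_h}(q)$. For $h=1$ this is the pair of §3.1.*
2. *$F_h(qk)=F_h(q)$, and $h\mapsto F_h$ is $O(3)$-equivariant.*
3. *The derivative of $F_h$ in the direction $f\in C^\infty(S^2)$ is*
$$\dot F(q)=-\tfrac18\,f\big(u(Z)-u(Z')\big).$$

*Proof.* Take $q_0$ in a slightly larger shell. Let $u,u'$ be the directions of the pair of §3.1 with center $q_0$, and put $y=\nabla h(u-u')$. The outer normal at $y$ is a positive multiple of $u-u'$. So the line through $y$ with direction $u$ is reflected to the line through $y$ with direction $u'$.

Lift these two lines to $Z,Z'$ close to the pair for the ball. Their center $q$ and half-chord $q'$ are smooth tame in $h$, and $q_0\mapsto q$ is close to the identity. After a cutoff outside a neighborhood of $U$, we invert this map and use $q\in U$ as the variable. Define
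$$F_h(q)=\tfrac12\,\omega(q,q')-\tfrac18\,h(u-u').$$

Let $h=h_s$ depend on a parameter, and take differentials in $(q,s)$. Since $m=y-\langle y,u\rangle u$, we have $\langle m,du\rangle=\langle y,du\rangle$, and likewise for $u'$. Proposition 2.1 gives
$$2\big(\omega(Z',dZ')-\omega(Z,dZ)\big)=\langle y,d(u-u')\rangle=d\big(h(u-u')\big)-\dot h(u-u')\,ds .$$
Expanding as in the proof of [CJ, Theorem 5.1], we also have
$$\omega(Z',dZ')-\omega(Z,dZ)=2\,d\big(\omega(q,q')\big)-4\,\omega(dq,q').$$
Together these give $dF=\omega(dq,q')-\frac18\dot h(u-u')\,ds$, which proves items 1 and 3.

Replacing $q_0$ by $q_0k$ replaces $(Z,Z')$ by $(Z'k,Zk)$. This sends $q$ to $qk$ and preserves both $\omega(q,q')$ and $u-u'$. The whole construction commutes with $O(3)$. This proves item 2. ∎

We now write an equation for a barrier. For a map $v$ defined on the unit sphere $S^3\subset\mathbb H$, set
$$v^\pm(x)=v(xe^{\pm i\delta/2}),\qquad Mv=\frac{v^++v^-}2,\qquad \Delta v=\frac{v^+-v^-}2,$$
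$$[v](x)=\frac1{2\pi}\int_0^{2\pi}v(xe^{i\theta})\,d\theta .$$
Let $(e_1,e_2,e_3)=(i,j,k)$ and $D_av(x)=\frac d{dt}\big|_{t=0}v(e^{te_a}x)$. The vector fields $D_a$ frame $S^3$ and commute with all right translations. In particular they commute with $M$, $\Delta$ and $[\,\cdot\,]$.

On smooth odd maps $S^3\to\mathbb H$, consider the involution $\iota v(x)=v(xk)k^{-1}$. It commutes with $M$ and anticommutes with $\Delta$. Let $\mathcal P$ and $\mathcal E$ be its $+1$ and $-1$ eigenspaces.

Let $\mathcal C$ be the space of smooth functions on $S^3$ invariant under $x\mapsto xe^{i\theta}$ and $x\mapsto xk$. These are the even functions of $\sigma(x)=xi\bar x\in S^2$.

**Definition 4.1.** Let $\Phi_0(x)=\sqrt{\cos\delta}\;x$. For $p=(\Phi,h)\in\mathcal P\times C^\infty(S^2)$ near $p_0=(\Phi_0,1)$, the *error* and the *action* are
$$E(p)=\Delta\Phi-X_{F_h}(M\Phi),\qquad W(p)=\Big[\tfrac12\,\omega(M\Phi,\Delta\Phi)-F_h(M\Phi)\Big].$$

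Item 2 above gives $X_{F_h}(qk)=-X_{F_h}(q)k$. Hence $E\in\mathcal E$ and $W\in\mathcal C$. Both are smooth tame in $p$. By §3.1, $E(p_0)=0$, and $W_0=W(p_0)$ is a constant.

If $E=0$, then $\Phi^\pm=M\Phi\pm X_{F_h}(M\Phi)$. By item 1,
$$\text{the line of }\Phi(x)\text{ is reflected to the line of }\Phi(xe^{i\delta})\quad\text{for all }x\in S^3. \tag{2}$$

For any $p$ near $p_0$, define
$$\nu(x)=u\big(q-X_{F_h}(q)\big)-u\big(q+X_{F_h}(q)\big),\quad q=M\Phi(x),\qquad R_\nu f=[f\circ\nu].$$
Then $\nu(xk)=\nu(x)$. At $p_0$ we have $\nu_0(x)=-2\sin\delta\;xk\bar x$. So $R_{\nu_0}f(x)$ is $2\sin\delta$ times the mean of $f$ over the great circle orthogonal to $\sigma(x)$. This is the Funk transform.

**Lemma 4.1.** *The derivative of $W$ at $p$ in the direction $(v,f)$ is*
$$[\omega(Mv,E)]+\tfrac18R_\nu f. \tag{3}$$
*Moreover,*
$$D_aW=[\omega(MD_a\Phi,E)],\qquad a=1,2,3. \tag{4}$$

*Proof.* The expression
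$$[\omega(Mv,\Delta w)]=\tfrac14[\omega(v^-,w^+)+\omega(w^-,v^+)]$$
is symmetric in $v$ and $w$. Together with $dF_h=\omega(\cdot,X_{F_h})$ and item 3, this gives (3). The same computation with $v=D_a\Phi$ and $f=0$ gives (4). ∎

This already restricts the possible deformations.

**Proposition 4.2.** *Suppose $(\Phi_\varepsilon,h_\varepsilon)$ is a smooth family of solutions of $E=0$ starting at $p_0$, with $h_\varepsilon=1+\varepsilon f+O(\varepsilon^2)$. Then the even part of $f$ is constant.*

*Proof.* By (4), $W$ is a constant function for each $\varepsilon$. By (3), $R_{\nu_0}f$ is then constant. The Funk transform multiplies spherical harmonics of degree $\ell$ by the Legendre value $P_\ell(0)$, which vanishes exactly for odd $\ell$. ∎

## 5 Existence of barriers

A constant even part only rescales the ball. Our main result says that there is no further restriction.

**Theorem 5.1.** *Let $f\in C^\infty(S^2)$ be odd. There is a smooth family $(\Phi_\varepsilon,h_\varepsilon)$ of solutions of $E=0$, defined for small $|\varepsilon|$ and starting at $p_0$, such that*
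$$h_\varepsilon=1+\varepsilon f+O(\varepsilon^2)\quad\text{in }C^\infty(S^2).$$
*The lines of $\Phi_\varepsilon(S^3)$ form a barrier $\Sigma_\varepsilon$ for the table $\Omega_\varepsilon$ with support function $h_\varepsilon$. On it, $T$ is smoothly conjugate to $x\mapsto xe^{i\delta}$ on $\mathbb{RP}^3$.*

*If $f$ is invariant under a closed subgroup $\Gamma\subset O(3)$, then $\Omega_\varepsilon$ and $\Sigma_\varepsilon$ can be chosen $\Gamma$-invariant.*

### 5.1 The linearized equation

Put $A=DX_{F_h}(M\Phi)$, a function on $S^3$ with values in $\mathfrak{sp}_4(\mathbb R)$. Define
$$Lv=\Delta v-A\,Mv,\qquad Kv=Mv-A\,\Delta v .$$
Then $L$ is the derivative of $E$ with respect to $\Phi$. For a scalar function $\xi$, direct expansion gives
$$Kv+Lv=(1-A)v^+,\qquad Kv-Lv=(1+A)v^-, \tag{5}$$
$$L(\xi v)=M\xi\;Lv+\Delta\xi\;Kv,\qquad L(D_a\Phi)=D_aE. \tag{6}$$

The symbol $O(E)$ denotes a term that is smooth tame in all its arguments and linear in the argument $E$. When a right-hand side $e$ is present, the term is also linear in $e$.

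We regard $\beta\in\mathcal C^3$ as a function with values in the imaginary quaternions. Then $x\mapsto\beta(x)\,xi$, written $\beta xi$, belongs to $\mathcal E$.

**Lemma 5.1.** *For $p$ near $p_0$ there is a smooth tame map $(p,e)\mapsto(v,\beta)\in\mathcal P\times\mathcal C^3$, linear in $e\in\mathcal E$, such that*
$$Lv+\beta xi=e+O(E). \tag{7}$$

*Proof.* **An adapted frame.** Let $J_a=D_a\Phi$ for $a=1,2,3$. Let $J_4$ be the multiple of $\Phi$ for which $\det(J_1,J_2,J_3,J_4)=1$. Since $A\in\mathfrak{sp}_4(\mathbb R)$, we have $\det(1-A)=\det(1+A)$. So (5) gives
$$\det(KJ+LJ)=\det(1-A)=\det(KJ-LJ),$$
where $KJ$ and $LJ$ are the matrices with columns $KJ_b$ and $LJ_b$, $b=1,\dots,4$.

By (6), the first three columns of $LJ$ are $D_aE$. Expanding both determinants, we get
$$\det(KJ_1,KJ_2,KJ_3,LJ_4)=O(E),\qquad \det KJ=\det(1-A)+O(E).$$
At $p_0$, the matrix $1-A$ is the differential of the diffeomorphism $q\mapsto Z$ of §3.1. Hence $KJ$ is a frame for $p$ near $p_0$, and
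$$LJ_4=\sum_{a=1}^3s_a\,KJ_a+O(E)$$
for some functions $s_a$ that are smooth tame in $p$.

For $v=\sum_a\xi_aJ_a+\eta J_4$, equation (6) now gives
$$Lv=\sum_{a=1}^3(\Delta\xi_a+s_aM\eta)\,KJ_a+\Delta\eta\;KJ_4+O(E).$$
Let $r_1,\dots,r_4$ be the coordinates of $e-\beta xi$ in the frame $KJ$. It suffices to solve
$$\Delta\eta=r_4,\qquad \Delta\xi_a=r_a-s_aM\eta . \tag{8}$$

**Small divisors.** All scalar functions here are even. On a Hopf circle, $\Delta$ multiplies the Fourier mode $e^{2il\theta}$ by $i\sin l\delta$. Let $\Delta^{-1}$ divide by this number for $l\ne0$ and annihilate the mean. The modes are orthogonal in every Sobolev space of $S^3$. By the Diophantine condition, $\Delta^{-1}$ therefore loses at most $\tau$ derivatives, and it is tame.

Take $\beta$ and a function $\eta_0$ constant on Hopf circles, and put
$$\eta=\eta_0+\Delta^{-1}r_4,\qquad \xi_a=\Delta^{-1}(r_a-s_aM\eta).$$
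These solve (8) provided that
$$[r_4]=0,\qquad [r_a-s_aM\eta]=0\quad(a=1,2,3). \tag{9}$$

**The averaged system.** The operators $M$ and $\Delta^{-1}$ commute with multiplication by functions that are constant on Hopf circles. So on each circle, (9) is a $4\times4$ linear system for $(\beta,\eta_0)$. Its matrix is smooth tame in $p$, and we check that it is invertible at $p_0$.

At $p_0$, the fields $KJ_b$, $LJ_4$ and $e_axi$ all commute with the Hopf flow. So the coordinates of $LJ_4$ and $e_axi$ in the frame $KJ$ are constant on Hopf circles. Up to sign, the matrix of (9) has these four coordinate vectors as its columns.

Now $J_4$ is a nonzero constant multiple of $x$, and (1) gives
$$Lx=-2\kappa'(|q|^2)\,|q|^2\cos\tfrac\delta2\;xi\ne0 .$$
The vectors $xi,\ e_1xi,\ e_2xi,\ e_3xi$ form a basis of $\mathbb H$. So (9) is uniquely solvable near $p_0$, with smooth tame dependence on $(p,e)$.

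**Symmetry.** The operator $L$ anticommutes with $\iota$, and $\iota(\beta xi)=-\beta(xk)\,xi$. Apply $(1-\iota)/2$ to (7). This preserves $e$, replaces $v$ by $(v+\iota v)/2\in\mathcal P$, and replaces $\beta$ by an element of $\mathcal C^3$. ∎

### 5.2 Proof of Theorem 5.1

We use the following form of the Nash–Moser theorem.

**Theorem** (Hamilton [Ha, Part III, Theorem 3.3.1]). *Let $\mathcal B(w,\varepsilon)$ be a smooth tame map from an open subset of a product of tame spaces to a tame space, with $\mathcal B(w_0,0)=0$. Suppose there are smooth tame maps $V(w,\varepsilon)e$, linear in $e$, and $Q(w,\varepsilon)\{e',e\}$, bilinear in $(e',e)$, such that*
$$D_w\mathcal B(w,\varepsilon)\,V(w,\varepsilon)e=e+Q(w,\varepsilon)\{\mathcal B(w,\varepsilon),e\}.$$
*Then there is a smooth map $\varepsilon\mapsto w(\varepsilon)$, defined near $0$, with $\mathcal B(w(\varepsilon),\varepsilon)=0$.*

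**Step 1: an equivalent equation.** Define $o_p:\mathcal E\to\mathcal C^3$ by
$$o_p(e)=\big([\omega(MD_a\Phi,e)]\big)_{a=1,2,3}.$$
Then $o_p(\beta xi)=G_p\beta$ for a $3\times3$ matrix $G_p$ with entries in $\mathcal C$. At $p_0$ it equals $\sqrt{\cos\delta}\,\cos(\delta/2)$ times the identity. So $G_p$ is invertible near $p_0$.

Let $\mathcal E_0=\ker o_{p_0}$. Let $\Pi$ be the tame projection of $\mathcal E$ onto $\mathcal E_0$ along the fields $\beta xi$. Set
$$\mathcal A(p)=\big(\Pi E(p),\;W(p)-W_0\big)\in\mathcal E_0\times\mathcal C .$$
Write $E=\Pi E+\gamma xi$ with $\gamma\in\mathcal C^3$, and apply $o_p$. By (4),
$$\gamma=G_p^{-1}\Big(\big(D_a(W-W_0)\big)_{a}-o_p(\Pi E)\Big).$$
So $E(p)$ is obtained from $\mathcal A(p)$ by a smooth tame family of linear maps. In particular $\mathcal A=0$ implies $E=0$, and every term $O(E)$ can be written as a term linear in $\mathcal A(p)$.

**Step 2: an approximate right inverse.** Let $(e,g)\in\mathcal E_0\times\mathcal C$. By Proposition A.1, there is $\varphi\in C^\infty(S^2)$ with $R_\nu\varphi=8g$, smooth tame in $(p,g)$ and linear in $g$.

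Let $\dot F$ be the derivative of $F_h$ in the direction $\varphi$. Apply Lemma 5.1 with right-hand side $e+X_{\dot F}(M\Phi)$ to obtain $v$. By (3) and (7),
$$D\mathcal A(p)(v,\varphi)=\Big(\Pi\big(Lv-X_{\dot F}(M\Phi)\big),\ g+[\omega(Mv,E)]\Big)=(e,g)+O(E).$$
Set $V(p)(e,g)=(v,\varphi)$. By Step 1,
$$D\mathcal A(p)\,V(p)=\mathrm{id}+Q(p)\{\mathcal A(p),\cdot\,\} \tag{10}$$
with $Q$ smooth tame and bilinear.

**Step 3: the first-order term.** Since $f$ is odd, $R_{\nu_0}f=0$. Let $\dot F$ now be the derivative of $F_h$ at $h=1$ in the direction $f$. Lemma 5.1 is exact at $p_0$, so it gives $v_1\in\mathcal P$ with $\Pi\big(Lv_1-X_{\dot F}(M\Phi_0)\big)=0$. Hence $p_1=(v_1,f)$ lies in the kernel of $D\mathcal A(p_0)$.

**Step 4: Nash–Moser.** Put $z=p_1+\varepsilon w$ and
$$\mathcal B(w,\varepsilon)=\varepsilon^{-2}\mathcal A(p_0+\varepsilon z)=D\mathcal A(p_0)w+\int_0^1(1-t)\,D^2\mathcal A(p_0+t\varepsilon z)\{z,z\}\,dt .$$
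The last expression is smooth tame, including at $\varepsilon=0$. It vanishes at $(w_0,0)$ for
$$w_0=-\tfrac12V(p_0)\,D^2\mathcal A(p_0)\{p_1,p_1\}.$$
Also $D_w\mathcal B=D\mathcal A(p_0+\varepsilon z)$. So (10) gives the hypothesis of Hamilton's theorem, with quadratic error $\varepsilon^2Q$. We obtain a smooth family
$$(\Phi_\varepsilon,h_\varepsilon)=p_0+\varepsilon p_1+\varepsilon^2w(\varepsilon)$$
of solutions of $E=0$.

For small $\varepsilon$, the function $h_\varepsilon$ is the support function of a table. The odd map $\Phi_\varepsilon$ is close to $\Phi_0$, so it induces an embedding of $\mathbb{RP}^3$ into $\mathbb A$. By (2), the image $\Sigma_\varepsilon$ is invariant and the embedding is the required conjugacy. Since $\Sigma_0$ is a barrier, so is $\Sigma_\varepsilon$.

**Step 5: symmetry.** Through Remark 1, $O(3)$ acts on $\mathcal P$ and $\mathcal E$ by conjugation, and on $\mathcal C$ by composition. The maps $E$ and $W$ are equivariant. So is $\Pi$, because $\mathcal E_0$ and the space of fields $\beta xi$ are invariant.

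If $f$ is $\Gamma$-invariant, restrict $\mathcal A$ to the $\Gamma$-fixed subspaces, and average $v_1$ and the values of $V$ and $Q$ over $\Gamma$. At a $\Gamma$-fixed $p$, the operator $D\mathcal A(p)$ commutes with this averaging. So (10) persists, and Step 4 gives $\Gamma$-fixed solutions. ∎

**Remark 3.** The barrier $\Sigma_\varepsilon$ is foliated by invariant circles, and every orbit on it is dense in its circle. For a trajectory on the outer side of $\Sigma_\varepsilon$, the angle with the boundary stays below $\delta+O(\varepsilon)$ forever. On the inner side it stays above $\delta-O(\varepsilon)$.

### 5.3 Tables without symmetry

**Corollary 5.1.** *Let $f$ be odd and let $\varepsilon\neq0$ be small.*

1. *If $f$ is not linear, then $\Omega_\varepsilon$ is not an ellipsoid. In particular, it has no convex caustic.*
2. *If $f\circ g-f$ is not linear for any $g\in O(3)\setminus\{1\}$, then $\Omega_\varepsilon$ has trivial isometry group.*

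*Proof.* The odd part of the support function of an ellipsoid is linear. The odd part of $h_\varepsilon$ is $\varepsilon f+O(\varepsilon^2)$, which is not linear for small $\varepsilon\ne0$. The assertion about caustics follows from [Be, Gr].

For item 2, suppose that $\Omega_\varepsilon$ has a non-trivial isometry along a sequence of nonzero values $\varepsilon\to0$. The table is bounded, so the linear part $g_\varepsilon$ of this isometry is not the identity. Replacing the isometry by a power, we may assume $\|g_\varepsilon-1\|\ge1$. The function
$$\frac{h_\varepsilon\circ g_\varepsilon-h_\varepsilon}{\varepsilon}=f\circ g_\varepsilon-f+O(\varepsilon)$$
is linear. Along a subsequence $g_\varepsilon\to g\ne1$, and $f\circ g-f$ is linear. This contradicts the hypothesis. ∎

For an example, take $f$ odd and supported in six small discs around $\pm e_1,\pm e_2,\pm e_3$. Choose it so that its only positive local maxima are $f(e_a)=a$. For any $g$, the function $f\circ g-f$ vanishes on an open set. If it is linear, it is therefore zero. Then $g$ fixes each $e_a$, so $g=1$.

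### 5.4 Higher dimensions

**Theorem 5.2.** *Let $d\ge3$, and let $\phi$ be a smooth odd function on $[-1,1]$. There is a smooth family of tables of revolution in $\mathbb R^d$, with support functions $1+\varepsilon\phi(n_1)+O(\varepsilon^2)$, each having a barrier. If $\phi$ is not linear, these tables are not ellipsoids for small $\varepsilon\ne0$.*

*Proof.* Apply Theorem 5.1 to $f(n)=\phi(n_1)$ and the group $\Gamma=O(2)$ fixing $e_1$. The barrier is a radial graph
$$\Sigma_\varepsilon=\big\{(u,m):\ |m|=r(\varepsilon,u,m/|m|)\big\},$$
where $r$ is a smooth $\Gamma$-invariant function of $\varepsilon$ and of an orthonormal pair $(u,v)$.

By G. Schwarz's theorem [Sc], a smooth function invariant under a compact linear group is a smooth function of generators of the invariant polynomials. For $\Gamma$ acting on pairs $(u,v)$, these generators are $u_1$, $v_1$ and the three scalar products of $u$ and $v$. On orthonormal pairs the scalar products are constant. After extending $r$ and $h_\varepsilon$ invariantly to the ambient vector spaces, we conclude that
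$$r=\tilde r(\varepsilon,u_1,v_1),\qquad h_\varepsilon(n)=\tilde h(\varepsilon,n_1)\quad\text{for }|n|=1,$$
with $\tilde r$ and $\tilde h$ smooth.

The same formulas define a smooth family of tables $\Omega^d_\varepsilon\subset\mathbb R^d$ and of hypersurfaces $\Sigma^d_\varepsilon$. At $\varepsilon=0$ these are the ball and the lines at distance $\cos\delta$ from its center. So only invariance remains to be checked.

Any line lies in a three-dimensional linear subspace $Y$ containing $e_1$. The table is symmetric under the orthogonal reflection fixing $Y$. Hence the trajectory stays in $Y$, and it is a trajectory of the table $\Omega^d_\varepsilon\cap Y$. This section equals the projection of $\Omega^d_\varepsilon$ to $Y$, so it is a copy of $\Omega_\varepsilon$. The lines of $\Sigma^d_\varepsilon$ contained in $Y$ form the corresponding copy of $\Sigma_\varepsilon$, which is invariant.

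The last assertion follows as in Corollary 5.1. ∎

## 6 Open questions

1. **Analytic tables.** Our tables are $C^\infty$. If $f$ is real analytic, can they be chosen real analytic?

2. **Symmetry in higher dimensions.** For $d\ge4$, is there a table with a barrier and a finite isometry group, other than an ellipsoid? The space of great circles then has larger dimension than the sphere, and the Funk transform is no longer onto.

3. **Several barriers.** Can a table other than an ellipsoid have two barriers, or a sequence of barriers accumulating at the glancing lines?

4. **Zoll surfaces.** Theorem 5.1 is a discrete counterpart of Guillemin's theorem. Is every positively curved Zoll surface in $\mathbb R^3$ a limit of boundaries of tables with barriers whose angles $\delta$ tend to zero?

## Appendix A. The perturbed Funk transform

**Proposition A.1.** *Let $\nu:S^3\to\mathbb R^3$ be near $\nu_0$, with $\nu(xk)=\nu(x)$. Then $R_\nu:C^\infty(S^2)\to\mathcal C$ has a linear right inverse that is smooth tame jointly in $\nu$ and the right-hand side.*

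As in [AMN], we compose $R_\nu$ with a back-projection and invert the result. We give a direct proof of the estimates. Below, $\operatorname{mean}_t$ is the mean over $t\in\mathbb R/\pi\mathbb Z$.

*Proof.* **Step 1: back-projection.** Put $n=\nu/|\nu|$ and $n_0(x)=-xk\bar x$. The fibers of $n_0$ are the circles $xe^{kt}$. Define
$$\Theta(x)=\frac{1-n(x)n_0(x)}{|1-n(x)n_0(x)|}\;x .$$
Conjugation by the first factor takes $n_0(x)$ to $n(x)$. So $\Theta$ is a diffeomorphism of $S^3$ near the identity, with $n_0\circ\Theta=n$ and $\Theta(xk)=\Theta(x)k$.

For $\varphi\in\mathcal C$, define $B_\nu\varphi\in C^\infty(S^2)$ by
$$B_\nu\varphi\,(n_0(y))=\operatorname{mean}_t\ \varphi\big(\Theta^{-1}(ye^{kt})\big).$$
This is smooth tame in $(\nu,\varphi)$. With $Y(y,t)=\Theta^{-1}(\Theta(y)e^{kt})$, we have
$$R_\nu B_\nu\varphi=\big[\,|\nu|\,\operatorname{mean}_t\ \varphi(Y(\cdot,t))\big].$$
It suffices to invert this operator on $\mathcal C$.

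**Step 2: polar coordinates.** Write $\bar y\,\sigma(Y(y,t))\,y=c\,i+\zeta j$, with $c\in\mathbb R$ and $\zeta\in\mathbb R+\mathbb Ri$. For $\nu=\nu_0$ we have $c=\cos2t$ and $\zeta=\sin2t$.

In general, $Y(y,0)=y$ and $Y(y,t+\pi/2)=Y(y,t)k$. So $\zeta$ vanishes wherever $\sin2t$ does. Hence
$$\zeta=\varrho\,e^{2i\vartheta}\sin2t,$$
where $\varrho$ and $\vartheta$ are smooth real functions of $(y,t)$, near $1$ and $0$ respectively. They are smooth tame in $\nu$, because division by $\sin 2t$ loses one derivative.

Define $t'$ near $t$ by $(\cos2t',\sin2t')=(c,\varrho\sin2t)$. Then
$$\sigma(Y(y,t))=\sigma\big(ye^{i\vartheta}e^{kt'}\big).$$
The map $\Xi(y,t)=(ye^{i\vartheta},t')$ is a diffeomorphism of $S^3\times\mathbb R/\pi\mathbb Z$ near the identity. It preserves the product of each Hopf circle with $\mathbb R/\pi\mathbb Z$. Changing variables on these tori, we get $R_\nu B_\nu=\mathcal N_b$, where
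$$\mathcal N_b\varphi=\Big[\,y\mapsto\operatorname{mean}_t\ b(y,t)\,\varphi(ye^{kt})\Big].$$
Here $b=(|\nu|/\mathcal J)\circ\Xi^{-1}$, and $\mathcal J$ is the Jacobian of $\Xi$ along the tori. The function $b$ is even in $y$ and smooth tame in $\nu$. For $\nu=\nu_0$ it is the constant $b_0=2\sin\delta$.

**Step 3: coercivity.** Expand $\varphi=\sum\varphi_\ell$ in spherical harmonics of $\sigma$, and put
$$\|\varphi\|_s^2=\sum_\ell(1+\ell)^{2s}\|\varphi_\ell\|_{L^2}^2 .$$
Expand also $\varphi(ye^{kt})=\sum_l\hat\varphi_l(y)e^{2ilt}$.

The mean of $\varphi_\ell$ over a circle of angular radius $2t$ is $P_\ell(\cos2t)$ times its value at the center. Therefore
$$\sum_le^{2ilt}\,\|\hat\varphi_l\|_{L^2}^2=\int_{S^3}\varphi(ye^{kt})\varphi(y)\,dy=\sum_\ell P_\ell(\cos2t)\,\|\varphi_\ell\|^2_{L^2}.$$
The generating function of the Legendre polynomials gives
$$P_\ell(\cos2t)=\sum_{r=0}^\ell c_rc_{\ell-r}\,e^{2i(\ell-2r)t},\qquad c_r=4^{-r}\binom{2r}r\asymp(1+r)^{-1/2}.$$
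Compare coefficients, and use $1+\ell\le(1+|l|)(1+\ell-|l|)$ for $|l|\le\ell$. Since $\varphi$ has only even degrees $\ell$, we obtain
$$\|\hat\varphi_l\|_{L^2}^2\le C(1+|l|)^{1/2}\|\varphi\|_{-1/2}^2,\qquad \|\hat\varphi_0\|_{L^2}^2\ge C^{-1}\|\varphi\|^2_{-1/2}. \tag{11}$$

Let $\varphi,\psi\in\mathcal C$, and let $b$ be any smooth function even in $y$. Invariance of the measure on $S^3$ gives
$$\langle\mathcal N_b\varphi,\psi\rangle_{L^2}=\int_{S^3}\operatorname{mean}_{s,t}\ b(ye^{ks},t-s)\,\varphi(ye^{kt})\,\psi(ye^{ks})\,dy .$$
For fixed $y$, expand in Fourier series in $s$ and $t$. By Cauchy–Schwarz, the inner mean is bounded in absolute value by
$$C\|b\|_{C^2}\Big(\sum_l\frac{|\hat\varphi_l(y)|^2}{1+l^2}\Big)^{1/2}\Big(\sum_l\frac{|\hat\psi_l(y)|^2}{1+l^2}\Big)^{1/2}.$$
Integrating in $y$ and using (11), we find
$$|\langle\mathcal N_b\varphi,\psi\rangle_{L^2}|\le C\|b\|_{C^2}\,\|\varphi\|_{-1/2}\,\|\psi\|_{-1/2}. \tag{12}$$

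Also $\langle\mathcal N_{b_0}\varphi,\varphi\rangle_{L^2}=b_0\|\hat\varphi_0\|_{L^2}^2$. Apply (12) to $b-b_0$ and use (11). For $b$ close to $b_0$ in $C^2$, this gives
$$\langle\mathcal N_b\varphi,\varphi\rangle_{L^2}\ge C^{-1}\|\varphi\|_{-1/2}^2. \tag{13}$$

**Step 4: tame estimates.** Let $\psi\in\mathcal C$. Let $\pi_N$ be the orthogonal projection onto even harmonics of degree at most $N$. By (13), there is a unique $\varphi_N$ in its range with $\pi_N\mathcal N_b\varphi_N=\pi_N\psi$.

The fields $D_a$ act on $S^2$ as infinitesimal rotations. They commute with $\pi_N$, and
$$D_a\mathcal N_b\varphi=\mathcal N_{D_ab}\,\varphi+\mathcal N_bD_a\varphi .$$
Apply a product $D^\gamma$ of at most $s$ of these fields to the equation, and pair with $D^\gamma\varphi_N$. By (12) and (13),
$$\|\varphi_N\|_{s-1/2}\le C_s\Big(\|\psi\|_{s+1/2}+\sum_{r=1}^s\|b\|_{C^{2+r}}\|\varphi_N\|_{s-r-1/2}\Big).$$
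The norm $\|b\|_{C^2}$ is bounded. Induction on $s$ and the interpolation inequalities then give, uniformly in $N$,
$$\|\varphi_N\|_{s-1/2}\le C_s\big(\|\psi\|_{s+1/2}+\|b\|_{C^{s+2}}\|\psi\|_{1/2}\big).$$

A subsequence converges to a solution $\varphi\in\mathcal C$ of $\mathcal N_b\varphi=\psi$ obeying the same bounds. It is unique by (13). The inverse is jointly continuous, by these bounds and the identity
$$\mathcal N_b^{-1}-\mathcal N_{b'}^{-1}=\mathcal N_b^{-1}(\mathcal N_{b'}-\mathcal N_b)\mathcal N_{b'}^{-1}.$$

Finally, if a smooth tame family of linear isomorphisms has a continuous tame family of inverses, then the inverses are smooth tame [Ha, Part II, Theorem 3.1.1]. So $B_\nu(R_\nu B_\nu)^{-1}$ is the required right inverse. ∎

## References

[ABB] L. Asselle, G. Benedetti, M. Berti. *Zoll magnetic systems on the two-torus: a Nash–Moser construction.* arXiv:2304.02765.

[AG] L. Ambrozio, D. Guajardo. *Equivariant constructions of spheres with Zoll families of minimal spheres.* arXiv:2501.16032.

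[AMN] L. Ambrozio, F. C. Marques, A. Neves. *Riemannian metrics on the sphere with Zoll families of minimal hypersurfaces.* arXiv:2112.01448.

[BB] M. Berezovik, M. Bialy. *Outer billiards of symplectically self-polar convex bodies.* arXiv:2501.12165.

[Be] M. Berger. *Seules les quadriques admettent des caustiques.* Bull. Soc. Math. France 123 (1995), 107–116.

[BFG] M. Bialy, C. Fierobe, A. Glutsyuk, M. Levi, A. Plakhov, S. Tabachnikov. *Open problems on billiards and geometric optics.* arXiv:2110.10750.

[Bi1] M. Bialy. *Gutkin billiard tables in higher dimensions and rigidity.* arXiv:1710.02919.

[Bi2] M. Bialy. *Billiard characterization of spheres.* arXiv:1807.07712.

[CJ] A. Chavez-Caliz, C. Jackman. *Outer contact billiards.* arXiv:2608.19393.

[CT] A. Clarke, D. Turaev. *Arnold diffusion in multidimensional convex billiards.* Duke Math. J. 172 (2023), 1813–1878.

[Gr] P. M. Gruber. *Only ellipsoids have caustics.* Math. Ann. 303 (1995), 185–194.

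[Gu] V. Guillemin. *The Radon transform on Zoll surfaces.* Adv. Math. 22 (1976), 85–119.

[Ha] R. S. Hamilton. *The inverse function theorem of Nash and Moser.* Bull. Amer. Math. Soc. 7 (1982), 65–222.

[KP] V. Kovachev, G. Popov. *Invariant tori for the billiard ball map.* Trans. Amer. Math. Soc. 317 (1990), 45–81.

[La] V. F. Lazutkin. *The existence of caustics for a billiard problem in a convex domain.* Math. USSR Izv. 7 (1973), 185–214.

[LGJV] R. de la Llave, A. González, À. Jorba, J. Villanueva. *KAM theory without action-angle variables.* Nonlinearity 18 (2005), 855–895.

[LM] M. Levi, J. Moser. *A Lagrangian proof of the invariant curve theorem for twist mappings.* Proc. Sympos. Pure Math. 69 (2001), 733–746.

[MY] A. E. Mironov, S. Yin. *Integrable Birkhoff billiards inside cones.* arXiv:2501.12843.

[Pe] I. C. Percival. *A variational principle for invariant tori of fixed frequency.* J. Phys. A 12 (1979), L57–L60.

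[Sc] G. W. Schwarz. *Smooth functions invariant under the action of a compact Lie group.* Topology 14 (1975), 63–68.
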